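\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}
\def\KK{\mathbb{K}}\def\FF{\mathbb{F}}\def\EE{\mathbb{E}}
\def\F{\mathcal{F}}\def\G{\mathcal{G}}\def\K{\mathcal{K}}
\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\def\e{\mathsf{e}}\def\rhot{\rho^{(2)}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[The grope and solvable filtrations are different]{Slopes, Massey products, and the difference between the grope and solvable filtrations of the knot concordance group}
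\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cochran, Orr, and Teichner proved that a knot bounding a grope of height $h+2$ in the 4-ball is $h$-solvable. We show that the converse fails for every integer or half-integer $h\ge3$: the group of $h$-solvable knots has infinite rank modulo the knots which bound gropes of height $h+2$. For each integer $n\ge 3$, the natural map $\G_{n+2}/\G_{n+2.5}\to\F_n/\F_{n.5}$ between the successive quotients of the two filtrations has cokernel of infinite rank.

The obstruction is an analogue for knots of Milnor's link invariants. We obtain it by completing the second-order Alexander module of a solution and decomposing it according to slopes.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares the two filtrations of the knot concordance group $\cC$ which Cochran, Orr, and Teichner defined by means of gropes and of solutions \cite{COT03}. Both are indexed by nonnegative half-integers. A knot lies in $\G_h$ if it bounds an embedded symmetric grope of height $h$ in $D^4$. It lies in $\F_h$ if its zero surgery bounds an \emph{$h$-solution}, a 4-manifold whose second homology is carried by surfaces lying deep in the derived series. The first condition approximates a slice disk, and the second approximates its exterior. They are related by the inclusion
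\[
\G_{h+2}\subset\F_h
\]
of \cite[Theorem 8.11]{COT03}. Whether this is always an equality has been open since the filtrations were introduced; see \cite[Section 2.1]{Kim}.

Let us recall what is known for integers $n\geq 2$. Cochran, Orr, and Teichner showed that $\F_2/\F_{2.5}$ has infinite rank \cite{COT04}. Cochran and Teichner found elements of infinite order in both $\F_n/\F_{n.5}$ and $\G_{n+2}/\G_{n+2.5}$ \cite{CT}. Infinite rank was proved by Cochran, Harvey, and Leidy for the first quotient \cite{CHL09,CHL11} and by Horn for the second \cite{Horn}. Further subgroups of infinite rank were found by Cha \cite{Cha} and by Kim \cite{Kim}, whose knots are independent in both quotients. In all of this work, a grope is ruled out by ruling out a solution, so the two filtrations are not distinguished. For links with sufficiently many components, Otto distinguished them using Milnor's invariants \cite{Otto}. These invariants vanish for knots.

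Our main theorem answers the question in the negative. Let $\cI_n\subset \F_n$ be the subgroup generated by all knots obtained from a slice knot by infection with knots of Arf invariant zero, along axes in the $n$-th derived subgroup of the knot group.

\begin{theorem}\label{thm:main}
Let $h\ge3$ be an integer or a half-integer. There are knots $K_2,K_3,\ldots$ in $\F_h$ with the following properties.
\begin{enumerate}
\item They are linearly independent modulo $\G_{h+2}$. In particular, $\F_h/\G_{h+2}$ has infinite rank.
\item If $h=n$ is an integer, they are linearly independent modulo $\G_{n+2}+\F_{n.5}+\cI_n$. In particular, the cokernel of $\G_{n+2}/\G_{n+2.5}\to\F_n/\F_{n.5}$ has infinite rank.
\end{enumerate}
\end{theorem}

The subgroups constructed in \cite{COT04,CT,CHL09,CHL11,Horn,Cha,Kim} lie in $\cI_n$. Thus the subgroup of $\F_n/\F_{n.5}$ generated by the $K_p$ meets their sum trivially. Our method does not decide the cases $h<3$.

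We outline the proof for $h=n$. Let $W$ be an $n$-solution with fundamental group $\pi$ and dual surfaces $L_j,D_j$. An alternating form $\xi$ on $\pi^{(n)}/\pi^{(n+1)}$ can be evaluated on these surfaces. If $W$ comes from a grope, each $D_j$ is the difference of two conjugate copies of one surface, so $\xi(D_j)=0$ whenever $\xi$ is invariant under conjugation. We construct invariant forms for which
\begin{equation}\label{eq:intro}
\sum_j\xi(L_j)\,\xi(D_j)
\end{equation}
vanishes on closed 4-manifolds. Gluing a hypothetical grope solution to an explicit solution then gives a contradiction. The sum \eqref{eq:intro} comes from a Massey product of length $2^n$.

The main difficulty is that the Alexander modules of the hypothetical solution are unknown. They could obstruct the Massey product or make it indeterminate. To deal with this, we complete the coefficient field of the second-order module at the trivial character. The module then splits into summands on which the meridian expands or contracts at a fixed rate, called the \emph{slope}. We take tensor products of such summands with irrationally related valuations. This makes every intermediate coefficient system in the Massey product a vector space over a skew field, so its cohomology sees only the surfaces $L_j$ and $D_j$.

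Several ingredients come from earlier work. Our use of the Cheeger--Gromov bound and of higher-order Blanchfield forms to control an unknown solution follows \cite{CT,CK,Kim}. The relation between Massey products and unipotent representations is due to Dwyer \cite{Dwyer}. The expression \eqref{eq:intro} is modelled on the computation of Milnor's invariants from intersections, by Cochran \cite{Coc} and by Conant, Schneiderman, and Teichner \cite{CST}. Park and Powell used triple linking numbers to obstruct knots from being homology ribbon \cite{PP}. Their obstruction requires the Alexander module of the knot to surject onto that of the solution, and we make no such assumption. Lemma~\ref{lem:tree} was suggested by Kuz'min's work on free abelianized extensions \cite{Kuz}. Slope decompositions are classical; we use the account in \cite{Ked}.

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:examples} constructs the knots $K_p$. In Section~\ref{sec:indep} we deduce Theorem~\ref{thm:main} from a vanishing theorem, which is proved in Section~\ref{sec:vanishing}.

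Manifolds are smooth, compact, and oriented, and modules are left modules. We write $M(K)$ for the zero surgery on $K$, and $[x,x']=xx'x^{-1}x'^{-1}$. The derived series is $\pi^{(0)}=\pi$, $\pi^{(i+1)}=[\pi^{(i)},\pi^{(i)}]$. Throughout, $n$ denotes the integer part of $h$.

\section{Preliminaries}\label{sec:prelim}

In this section we isolate a property of the solutions which come from gropes. We then state the results on signatures, linking forms, and slopes that we use.

\subsection{The grope and solvable filtrations}

A \emph{grope of height $1$} is a connected surface $\Sigma$ with one boundary circle. Let $\{\alpha_j,\beta_j\}$ be a symplectic basis of curves on $\Sigma$. Attaching gropes of height $i$ to all these curves gives a grope of height $i+1$. Attaching gropes of height $i$ to the $\alpha_j$ and of height $i-1$ to the $\beta_j$ gives a grope of height $i.5$. A grope in $D^4$ is required to be embedded, with a neighborhood which is the product of $\R$ with its standard neighborhood in $\R^3$.

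Let $W$ be a 4-manifold with fundamental group $\pi$. An \emph{$i$-surface} is a closed connected surface in $W$ whose fundamental group maps into $\pi^{(i)}$. An \emph{$n$-system} is a finite family of embedded $n$-surfaces $L_j,D_j$ with trivial normal bundles, which are disjoint except that $L_j$ meets $D_j$ in one transverse positive point. It is an \emph{$n.5$-system} if, in addition, the $L_j$ are $(n+1)$-surfaces.

An \emph{$h$-solution} for $K$ is a spin 4-manifold $W$ with boundary $M(K)$, such that $H_1(M(K))\to H_1(W)$ is an isomorphism and $H_2(W)$ has a basis represented by an $h$-system. The equivalence with the definition by equivariant intersection forms is explained in \cite[Sections 7 and 8]{COT03}.

For an $n$-surface $S$ with symplectic basis $\{x_l,x_l'\}$, define
\[
\kappa(S)=\sum_l x_l\wedge x_l'\ \in\ \Z\otimes_{\Z\pi}\textstyle\bigwedge^2\big(\pi^{(n)}/\pi^{(n+1)}\big).
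\]
If $\xi$ is a conjugation invariant alternating form on $\pi^{(n)}/\pi^{(n+1)}$, we write $\xi(S)$ for its value on $\kappa(S)$.

\begin{definition}
Let $\cD_h$ be the set of knots which have an $h$-solution with $\kappa(D_j)=0$ for all $j$.
\end{definition}

The condition $\kappa(D_j)=0$ persists when $W$ is embedded in a larger 4-manifold. So the gluing constructions which show that $\F_h$ is a subgroup of $\cC$ show the same for $\cD_h$.

\begin{proposition}\label{prop:grope}
For $h\ge 1$ we have $\G_{h+2}\subset\cD_h$. Moreover, $\F_{n.5}+\cI_n\subset\cD_n$.
\end{proposition}

\begin{proof}
We use the construction behind \cite[Theorem 8.11]{COT03}. Let $K$ bound a grope of height $h+2$ whose bottom stage $\Sigma$ has genus $r$. Let $P_j$ and $Q_j$ be the second stage surfaces attached to $\alpha_j$ and $\beta_j$. Let $X$ be the exterior of $\Sigma$ in $D^4$. The standard neighborhood of the grope identifies the normal circle bundle of $\Sigma$ with $\Sigma\times S^1$. The surfaces $P_j$ and $Q_j$ meet it in $\alpha_j\times\{\theta_j\}$ and $\beta_j\times\{-\theta_j\}$, for some $\theta_j\in S^1$.

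Let $N$ be a handlebody bounded by $\Sigma\cup D^2$ in which the $\alpha_j$ bound disjoint disks, and put $W=X\cup_{\Sigma\times S^1}(N\times S^1)$. Then $\partial W=M(K)$, the group $H_1(W)\cong\Z$ is generated by a meridian, and $W$ has Euler characteristic $2r$. By duality, $H_2(W)\cong\Z^{2r}$.

Let $L_j$ be $P_j$ capped off by a disk in $N\times\{\theta_j\}$. Let $D_j$ be obtained by cutting the torus $\beta_j\times S^1$ along $\beta_j\times\{-\theta_j\}$ and attaching two parallel copies of $Q_j$. The higher stages of the grope show that these surfaces form an $h$-system. Their intersection matrix is even and unimodular of rank $2r$. So they form a basis of $H_2(W)$, and $W$ is spin. The two copies of $Q_j$ in $D_j$ have opposite orientations, and the annulus joining them runs once around a meridian. Their contributions to $\kappa(D_j)$ are therefore conjugate and of opposite sign. Hence $\kappa(D_j)=0$.

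For $\F_{n.5}\subset\cD_n$, interchange $L_j$ and $D_j$. Finally, consider a generator of $\cI_n$. Its standard $n$-solution is the union of a slice disk exterior with $0$-solutions having infinite cyclic fundamental group \cite[Proposition 3.1]{COT04}. All the surfaces lie in these $0$-solutions, so $\kappa$ vanishes on them.
\end{proof}

\subsection{Signatures and linking forms}

A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. For such a group $\Gamma$, the ring $\Q\Gamma$ has a skew field of fractions $\K$. We use the following results from \cite[Proposition 2.11 and Theorems 2.13, 4.2, 4.4]{COT03}.

\begin{theorem}\label{thm:COT}
Let $W$ be a $3$-solution with boundary $M$, and let $\phi\colon\pi_1W\to\Gamma$ be a homomorphism to a PTFA group which is nontrivial on the meridian. Suppose $\Gamma^{(3)}=1$.
\begin{enumerate}
\item $H_*(M;\K)=0$ and $H_i(W;\K)=0$ for $i\ne2$. Hence $\dim_\K H_2(W;\K)=b_2(W)$.
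\item The von Neumann invariant $\rhot(M,\phi)$ is zero.
\item Let $\cR$ be a PID with $\Q\Gamma\subset\cR\subset\K$, obtained from $\Q\Gamma$ by Ore localization. Then the kernel of $H_1(M;\cR)\to H_1(W;\cR)$ is its own annihilator under the nonsingular Blanchfield form with values in $\K/\cR$.
\end{enumerate}
\end{theorem}

We also need three properties of $\rhot$.
\begin{enumerate}
\item[(R1)] For a fixed closed 3-manifold $M$, the numbers $|\rhot(M,\phi)|$ are bounded independently of $\phi$ \cite{CG}.
\item[(R2)] If $\phi$ kills the longitude of each summand of a connected sum of knots, then $\rhot$ of the zero surgery is the sum of the invariants of the summands \cite[Lemma 4.2]{COT04}.
\item[(R3)] Suppose $K'$ is obtained from $K$ by infection with $J$ along null-homologous axes $\delta_i$. Suppose $\phi$ maps $\pi_1M(K')$ to a PTFA group, with abelian image on each copy of the exterior of $J$. Then $\phi$ induces a homomorphism on $\pi_1M(K)$, and
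\[
\rhot(M(K'),\phi)=\rhot(M(K),\phi)+\#\{i:\phi(\delta_i)\ne1\}\cdot\rho_0(J).
\]
Here $\rho_0(J)$ is the average of the signature function of $J$ \cite[Propositions 3.2 and 5.1]{COT04}.
\end{enumerate}

\subsection{Slopes}\label{subsec:slopes}

Let $A\ne0$ be a $\Q[t^{\pm1}]$-module of finite dimension over $\Q$, and let $\Gamma=A\rtimes\langle t\rangle$. Let $\KK$ be the fraction field of the group ring $\Q[A]$. The skew Laurent polynomial ring $\cR=\KK[t^{\pm1}]$ is a PID as in Theorem~\ref{thm:COT}(3).

Let $\FF_d$ be the space of homogeneous elements of degree $d$ in the fraction field of the symmetric algebra $\Sym(A)$. The formal sums $\sum_{d\ge d_0}f_d$ with $f_d\in\FF_d$ form a field $\FF$. It is complete for the discrete valuation $v$ given by the lowest degree. The map $\alpha\mapsto e^\alpha$ embeds $\Q[A]$, and hence $\KK$, in $\FF$. The action of $t$ and the involution $\alpha\mapsto-\alpha$ extend to automorphisms of $\FF$ which preserve each $\FF_d$.

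A \emph{difference module} is a finite-dimensional $\FF$-vector space $\cV$ with a bijective semilinear action of $t$. It is a $\Gamma$-module, with $\alpha\in A$ acting by $e^\alpha$. We denote by $\overline\cV$ the same $\Gamma$-module with scalar multiplication twisted by the involution. Thus $\alpha$ acts on $\overline\cV$ by the scalar $e^{-\alpha}$.

A basis of $\cV$ defines a valuation $v$ on $\cV$, the minimum of the valuations of the coordinates. We say that $\cV$ is \emph{pure of slope $\lambda$} if $v(t^jx)-v(x)-j\lambda$ is bounded for $x\ne0$ and $j\in\Z$. The following is a special case of the results of \cite[Section 14.4]{Ked}.

\begin{theorem}\label{thm:slopes}
Every difference module has a unique decomposition $\cV=\bigoplus_{\lambda\in\Q}\cV_\lambda$ with $\cV_\lambda$ pure of slope $\lambda$. If $\cV$ is the cyclic module with relation $\sum f_jt^j$, then $\dim\cV_0$ is the difference between the largest and the smallest $j$ for which $v(f_j)$ is minimal.
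\end{theorem}

Homomorphisms preserve this decomposition. For a finitely generated torsion $\cR$-module $N$, put
\[
N^\sharp=\bigoplus_{\lambda\ne0}(\FF\otimes_\KK N)_\lambda .
\]
This is an exact functor. Since $t$ expands or contracts on each summand, $N^\sharp$ has no $\Q[t^{\pm1}]$-torsion. Moreover, $\dim N^\sharp$ is unchanged when $N$ is replaced by its conjugate dual with values in $\K/\cR$. Indeed, it suffices to check this for cyclic modules. There, duality replaces the relation $\sum f_jt^j$ by $\sum t^{-j}\bar f_j$, and Theorem~\ref{thm:slopes} applies.

If $\cV$ is pure of integer slope $\lambda$, it has a basis for which
\begin{equation}\label{eq:exact}
v(tx)=v(x)+\lambda\qquad\text{for all }x .
\end{equation}
To see this, let $\varpi\in\FF$ be a uniformizer. The translates of a lattice under all powers of $\varpi^{-\lambda}t$ form a bounded family, so their sum is an invariant lattice. We always use a basis of such a lattice.

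Suppose $\cU$ is pure of nonzero integer slope, and let $\epsilon=\pm1$ be the sign of the slope. A \emph{functional} on $\cU$ will mean a continuous $\Q$-linear map $u\colon\cU\to\Q((y))$ such that $u(tx)=y^\epsilon u(x)$.

\begin{lemma}\label{lem:functional}
If $\cU'\subset\cU$ is a difference submodule and $x\notin\cU'$, there is a functional $u$ with $u(\cU')=0$ and $u(x)\ne0$.
\end{lemma}

\begin{proof}
The quotient $\cU/\cU'$ is pure of the same slope, so we may assume $\cU'=0$. Let $\Lambda=\{v\ge0\}$, and choose a $\Q$-linear complement $C$ of $t^\epsilon\Lambda$ in $\Lambda$. By completeness, every element of $\cU$ is uniquely a sum $\sum_{j\ge j_0}t^{\epsilon j}c_j$ with $c_j\in C$. Send it to $\sum\theta(c_j)y^j$, where $\theta\colon C\to\Q$ is linear and is nonzero on some coefficient of $x$.
\end{proof}

\section{Construction of examples}\label{sec:examples}

We first construct ribbon knots $R_p$, and then obtain $K_p$ by surgery on a Hopf link in the complement of $R_p$.

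For each integer $p\ge2$, consider the group
\[
H_p=\big\langle\, t,g,a,b\ \big|\ g=[g^p,t],\quad a=[[g,a],t^{-1}],\quad b=[[g,[g,b]],t]\,\big\rangle .
\]
Note that $g\in H_p^{(1)}$ and $a,b\in H_p^{(2)}$. In terms of the generators $t$, $x_1=gt$, $x_2=ta^{-1}$, $x_3=bt$, the relations have the form $x_i=w_itw_i^{-1}$. Take a 4-component unlink with meridians $t,x_1,x_2,x_3$, and join the first component to the others by three bands which follow the words $w_i$. The result is a ribbon knot $R_p^0$, whose ribbon disk exterior has fundamental group $H_p$.

By (R1), we can choose a knot $J_p$ with $\rho_0(J_p)>|\rhot(M(R_p^0),\phi)|$ for all $\phi$. Let $\delta_1,\delta_2,\delta_3$ be small circles linking the three bands; we call them the \emph{band curves}. Let $R_p$ be obtained from $R_p^0$ by infection with $J_p$ along the band curves, that is, by tying $J_p$ into each band. Then $R_p$ is again a ribbon knot with disk group $H_p$. The map $\pi_1M(R_p)\to H_p$ is onto, and its kernel is normally generated by the band curves.

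The rational Alexander module of $H_p$ is $\Q[t^{\pm1}]/(pt-p+1)$, generated by $g$. So the Alexander polynomial of $R_p$ is
\[
\Delta_p=(pt-p+1)((p-1)t-p).
\]
These polynomials are pairwise coprime.

Put $q=2^{n-3}$. Define balanced iterated commutators by $\langle c_1\rangle=c_1$ and
\[
\langle c_1,\ldots,c_{2s}\rangle=[\langle c_1,\ldots,c_s\rangle,\langle c_{s+1},\ldots,c_{2s}\rangle].
\]
In $H_p$, set $c^+=[a,gag^{-1}]$ and $c^-=[a,b]$. Then set
\[
\eta^\pm=\langle tc^\pm t^{-1},\,t^2c^\pm t^{-2},\ldots,t^qc^\pm t^{-q}\rangle\in H_p^{(n)},\qquad
\zeta_l=[\eta^+,t^l\eta^-t^{-l}]\in H_p^{(n+1)}.
\]
Lift $\eta^\pm$ to $\pi_1(S^3\smallsetminus R_p)^{(n)}$, and lift $\zeta_l$ by the same formula, with $t$ a meridian.

Take the two standard disks bounded by a Hopf link, and add a trivial handle to each. This gives punctured tori $S_1$ and $S_2$ meeting in a single clasp. A regular neighborhood $N_p$ of their union is a handlebody of genus four, whose fundamental group is freely generated by symplectic bases of $S_1$ and $S_2$. Isotope $N_p$ in $S^3$ so that it misses $R_p$. By passing its handles through $R_p$, we can make the four generators represent any prescribed elements of the knot group. We arrange that
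\begin{itemize}
\item the basis of $S_2$ is $(\eta^+,\eta^-)$;
\item the basis of $S_1$ is $(\eta^+,\eta^-)$ if $h=n$, and is $(\zeta_1,\zeta_2)$ if $h=n.5$.
\end{itemize}
Zero surgery on the Hopf link $\partial S_1\cup\partial S_2$ yields $S^3$ again. We define $K_p$ to be the image of $R_p$.

Let $C_p$ be the trace of this surgery on $M(R_p)$. The curves $\partial S_i$ are null-homologous in the complement of $R_p$. So $C_p$ is a cobordism from $M(R_p)$ to $M(K_p)$, and both inclusions induce isomorphisms on $H_1$. Push $S_1$ and $S_2$ to different depths, and cap them off with the cores of the 2-handles. This gives an $h$-system $\{L,D\}$ in $C_p$, with $S_1\subset L$ and $S_2\subset D$. It represents a basis of the second homology of $C_p$ relative to either end. The union of $C_p$ with the ribbon disk exterior of $R_p$ is therefore an $h$-solution. Thus $K_p\in\F_h$.

\section{Infinite rank subgroups of the quotients}\label{sec:indep}

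In this section we show that the knots $K_p$ are linearly independent modulo $\cD_h$. By Proposition~\ref{prop:grope}, this proves Theorem~\ref{thm:main}.

\subsection{Representations obtained from a solution}

Let $R=\#_s\,m_sR_s$ be a finite linear combination, and fix $p$ with $m_p>0$. Let $V$ be the exterior of the boundary connected sum of the ribbon disks. Then $\pi_1V$ is a free product of copies of the groups $H_s$, amalgamated along the meridian. We denote the generators of the copies of $H_p$ by $t,g_\nu,a_\nu,b_\nu$, where $1\le\nu\le m_p$.

\begin{proposition}\label{prop:rep}
Let $W$ be any $3$-solution for $R$, and let $Z=W\cup_{M(R)}-V$. There are a group $\Gamma=A\rtimes\langle t\rangle$ as in Section~\ref{subsec:slopes}, a difference module $\cV$, and a homomorphism
\[
(z,\phi)\colon\pi_1Z\to\cV\rtimes\Gamma
\]
which sends the meridian to $t$ and has the following properties.
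\begin{enumerate}
\item Each copy of $H_s$ with $s\ne p$ has image $\langle t\rangle$.
\item Each $\phi(g_\nu)$ is a nonzero element of $A$.
\item The elements $z(a_\nu)$ are linearly independent, and each spans a $t$-invariant line in $\cV_1$. Each $z(b_\nu)$ is a nonzero element of $\cV_{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $M=M(R)$, and let $\mu$ be its meridian.

\emph{Step 1: an extension criterion.} Let $\psi\colon\pi_1W\to G$ be a homomorphism to a PTFA group with $G^{(3)}=1$. Suppose that $\psi(\mu)\ne1$, and that
\begin{enumerate}
\item[(a)] $\psi$ kills the longitude of each summand of $R$;
\item[(b)] $\psi$ has cyclic image on each summand $\pm R_s$ with $s\ne p$;
\item[(c)] $\psi$ sends all band curves into an abelian normal subgroup of $G$.
\end{enumerate}
We claim that $\psi$ kills all band curves, and hence extends over $Z$.

By Theorem~\ref{thm:COT}(2) and (R2), the $\rhot$-invariants of the summands add up to zero. If $\psi$ kills the band curves of a summand, then it extends over the ribbon disk exterior of that summand, which therefore contributes zero. By (b), every other summand is a copy of $R_p$. By (c), (R3), and the choice of $J_p$, such a copy makes a positive contribution. So there are no such copies, and the claim follows.

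\emph{Step 2: the metabelian representation.} Let $A$ be the sum of the primary components of $H_1(W,\mu;\Q[t^{\pm1}])\cong H_1(W;\Q[t^{\pm1}])$ which belong to the factors of $\Delta_p$. Sending a loop to the relative homology class of its lift is a cocycle which vanishes on $\mu$. Projecting it to $A$ defines $\phi\colon\pi_1W\to\Gamma=A\rtimes\langle t\rangle$.

Conditions (a) and (c) hold because $\Gamma$ is metabelian. Condition (b) holds because $\Delta_s$ is prime to $\Delta_p$. Hence $\phi$ extends over $Z$. Thus, on $\Delta_p$-primary parts, the kernel of $H_1(M;\Q[t^{\pm1}])\to H_1(V;\Q[t^{\pm1}])$ is contained in the corresponding kernel for $W$. Both kernels have half the dimension of this primary part, by Theorem~\ref{thm:COT}(3) and the symmetry of $\Delta_p$. So they are equal. Since $g_\nu$ is nonzero in $H_1(V;\Q[t^{\pm1}])$, this proves (2).

\emph{Step 3: the second-order representation.} With $\cR=\KK[t^{\pm1}]$, put $\cV=H_1(W,\mu;\cR)^\sharp$. Define the cocycle $z\colon\pi_1W\to\cV$ as in Step 2. We check the conditions of Step 1 for $(z,\phi)$.

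The longitude of a summand lies in the kernel of $\phi$ and commutes with $\mu$. So its image is a $t$-invariant vector of $\cV$, which must be zero. On a summand $\pm R_s$ with $s\ne p$, the cocycle $z$ factors through the classical Alexander module. It vanishes there because $\cV$ has no $\Q[t^{\pm1}]$-torsion. The band curves map into $\cV$ by Step 2. Therefore $(z,\phi)$ extends over $Z$, and (1) holds.

The map $H_1(W;\cR)\to H_1(W,\mu;\cR)$ is injective. Consequently the kernel of the surjection $H_1(M;\cR)^\sharp\to H_1(V;\cR)^\sharp$ is contained in the kernel of $H_1(M;\cR)^\sharp\to H_1(W;\cR)^\sharp$. Both have half the dimension of $H_1(M;\cR)^\sharp$, by Theorem~\ref{thm:COT}(3) and the invariance of $\dim N^\sharp$ under duality. So they are equal, and $z$ induces an injection $H_1(V;\cR)^\sharp\to\cV$.

The elements $a_\nu$ and $b_\nu$ lie in the kernel of $\phi$. The relations of $H_p$ show that their classes in $H_1(V;\cR)$ are annihilated, respectively, by
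\[
f_\nu=1-(1-t^{-1})(g_\nu-1)\qquad\text{and}\qquad f'_\nu=1-(1-t)(g_\nu-1)^2 .
\]
Conversely, the presentation of $\pi_1V$ gives a cocycle with values in $\cR/\cR f_\nu$ which sends $a_\nu$ to $1$ and all other generators to $0$. The same holds for $b_\nu$ and $f'_\nu$. Hence these classes generate a submodule isomorphic to $\bigoplus_\nu(\cR/\cR f_\nu\oplus\cR/\cR f'_\nu)$.

By (2), $g_\nu-1$ has valuation $1$. So each of these summands has dimension one over $\KK$. The two relations read
\[
t(2-g_\nu)\,a_\nu=-(g_\nu-1)\,a_\nu,\qquad t(g_\nu-1)^2\,b_\nu=\big((g_\nu-1)^2-1\big)\,b_\nu .
\]
Thus the slopes are $1$ and $-2$, which proves (3).
\end{proof}

\subsection{A vanishing theorem}

Let $Z$ be a closed 4-manifold with fundamental group $\pi$. Suppose we are given a homomorphism $(z,\phi)\colon\pi\to\cV\rtimes\Gamma$, where $\cV$ is a difference module. Let $z_\lambda$ be the component of $z$ in $\cV_\lambda$. For $\gamma\in\pi$, let $|\gamma|$ be the exponent of $t$ in $\phi(\gamma)$. The difference modules
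\[
\cU^+=\cV_1\otimes_\FF\overline{\cV_1},\qquad \cU^-=\cV_1\otimes_\FF\overline{\cV_{-2}}
\]
are pure of slopes $2$ and $-1$. The diagonal action of $A$ on them is trivial. Fix functionals $u^\pm$ on $\cU^\pm$. For $x,x'\in\pi^{(2)}$, define
\begin{align*}
w^+(x,x')&=u^+\big(z_1(x)\otimes z_1(x')-z_1(x')\otimes z_1(x)\big),\\
w^-(x,x')&=u^-\big(z_1(x)\otimes z_{-2}(x')-z_1(x')\otimes z_{-2}(x)\big).
\end{align*}
For $f\in\Q((y))$ and $i\geq1$, we write $f(y^i)$ for the result of substituting $y^i$ for $y$.

The balanced Lie bracket of noncommuting variables $c_1,\ldots,c_q$ expands as a sum $\sum_{\sigma}\epsilon(\sigma)c_{\sigma(1)}\cdots c_{\sigma(q)}$ over permutations. This defines coefficients $\epsilon(\sigma)\in\{0,\pm1\}$, with $\epsilon(\mathrm{id})=1$.

\begin{theorem}\label{thm:vanishing}
Let $n\ge3$ and $q=2^{n-3}$. Suppose $Z$ contains an $n$-system $\{L_j,D_j\}$ which represents a basis of both $H_2(Z;\K)$ and $H_2(Z;\Q(t))$.
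\begin{enumerate}
\item There are homomorphisms $U^\pm\colon\pi^{(n)}\to\Q((y))$ such that, for all $x_i,x_i'\in\pi^{(2)}$,
\begin{equation}\label{eq:U}
U^\pm\big\langle[x_1,x_1'],\ldots,[x_q,x_q']\big\rangle=\sum_\sigma\epsilon(\sigma)\prod_{i=1}^q w^\pm(x_{\sigma(i)},x'_{\sigma(i)})(y^i).
\end{equation}
They satisfy $U^\pm(\gamma x\gamma^{-1})=y^{\pm e|\gamma|}U^\pm(x)$, where $e=q(q+1)/2$. In particular,
\[
\xi(x,x')=U^+(x)U^-(x')-U^+(x')U^-(x)
\]
is a conjugation invariant alternating form on $\pi^{(n)}/\pi^{(n+1)}$.
\item We have $\sum_j\xi(L_j)\,\xi(D_j)=0$.
\item Suppose the system is an $n.5$-system. Let $Z^\circ$ be the exterior of the surfaces $L_j$, and let $\pi^\circ=\pi_1Z^\circ$. The fundamental group of each boundary component $L_j\times S^1$ maps into $(\pi^\circ)^{(n+1)}$. There are conjugation invariant homomorphisms $X_1,X_2,X_3\colon(\pi^\circ)^{(n+1)}\to\Q((y))$ with $X_i([x,x'])=\xi(x,x')(y^i)$ for $x,x'\in(\pi^\circ)^{(n)}$, and
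\[
\sum_j\big\langle X_1\cup X_2\cup X_3,\,[L_j\times S^1]\big\rangle=0 .
\]
\end{enumerate}
\end{theorem}

This is the technical core of the paper. We prove it in Section~\ref{sec:vanishing}.

\subsection{Linear independence of examples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a nontrivial linear combination $K=\#_s\,m_sK_s$ lies in $\cD_h$. Replacing $K$ by $-K$ if necessary, we may assume $m_p>0$ for some $p$. Let $W_0$ be an $h$-solution for $K$ with $\kappa(D_j)=0$ for all $j$.

The knot $K$ is obtained from $R=\#_s\,m_sR_s$ by surgery on one Hopf link in each summand. Let $C$ be the trace of these surgeries. Then $W=W_0\cup-C$ is an $h$-solution for $R$. Its $h$-system consists of that of $W_0$, together with one pair of surfaces for each summand. Apply Proposition~\ref{prop:rep} to $W$. By Theorem~\ref{thm:COT}(1), both $M(R)$ and $V$ are acyclic over $\K$ and over $\Q(t)$. The $h$-system has a hyperbolic intersection matrix and consists of $b_2(W)$ surfaces. It is therefore a basis of $H_2(Z)$ with either of these coefficients, and Theorem~\ref{thm:vanishing} applies.

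We now choose the functionals. Let $\alpha_\nu=\phi(g_\nu)\in A$. By Proposition~\ref{prop:rep},
\begin{align*}
w^+(a_\nu,g_\nu a_\nu g_\nu^{-1})&=u^+\big((e^{-\alpha_\nu}-e^{\alpha_\nu})\,z(a_\nu)\otimes z(a_\nu)\big),\\
w^-(a_\nu,g_\nu a_\nu g_\nu^{-1})&=0,\\
w^-(a_\nu,b_\nu)&=u^-\big(z(a_\nu)\otimes z(b_\nu)\big).
\end{align*}
The tensors $z(a_\nu)\otimes z(a_\nu)$ span independent $t$-invariant lines. By Lemma~\ref{lem:functional}, we can choose $u^+$ so that the first expression is nonzero for $\nu=1$ and zero for $\nu\ne1$. Choose $u^-$ so that the third expression is nonzero for $\nu=1$. Call these two nonzero values $f^+$ and $f^-$.

By \eqref{eq:U}, we have $U^-(\eta^+)=0$ in every summand. We also have $U^+(\eta^+)=0$ in every summand except the first copy of $R_p$. In that copy,
\[
U^\pm(\eta^\pm)=\Big(\prod_{i=1}^qf^\pm(y^i)\Big)\sum_\sigma\epsilon(\sigma)\,y^{\pm\sum_ii\sigma(i)} .
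\]
This is nonzero, because the identity is the only permutation which maximizes $\sum_ii\sigma(i)$. Hence $\xi(\eta^+,\eta^-)$ has a nonzero value $\xi_0$ in the first copy of $R_p$, and vanishes in all other summands.

Let $\{L,D\}$ be the pair of surfaces belonging to this copy. Every other pair of the $h$-system of $Z$ satisfies $\xi(D_j)=0$. For the pairs in $W_0$, this is because $\kappa(D_j)=0$.

If $h=n$, Theorem~\ref{thm:vanishing}(2) gives $0=\xi(L)\xi(D)=\pm\xi_0^2$. This is a contradiction.

Suppose $h=n.5$. The meridian of $L_j$ bounds the punctured surface $D_j\cap Z^\circ$, so $X_i$ takes the value $\pm\xi(D_j)(y^i)$ on it. If $\xi(D_j)=0$, all three classes $X_i$ on $L_j\times S^1$ are pulled back from $L_j$, and their product vanishes. So only $L\times S^1$ contributes to the sum in Theorem~\ref{thm:vanishing}(3).

Up to a common sign, the $X_i$ take the same values on the meridian of $L$ as on $\zeta_0$. Push a symplectic basis of $L$ into $L\times S^1$. The resulting curves are homotopic to $\zeta_1$ and $\zeta_2$ by homotopies in $N_p\times[0,1]$, which miss every other $L_j$. So in $\pi^\circ$ they differ from $\zeta_1$ and $\zeta_2$ by products of conjugates of the meridian of $L$ and its inverse. The contribution of $L\times S^1$ is therefore, up to sign,
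\[
\det\big(X_i(\zeta_l)\big)_{1\le i\le3,\ 0\le l\le2}=\det\big(y^{-eil}\,\xi_0(y^i)\big)_{i,l}.
\]
This is a nonzero multiple of the Vandermonde determinant of $y^{-e},y^{-2e},y^{-3e}$. Again we have a contradiction.
\end{proof}

\section{Massey products with coefficients of generic slope}\label{sec:vanishing}

This section proves Theorem~\ref{thm:vanishing}. We construct coefficient systems in Section~\ref{subsec:coeff} and a trace in Section~\ref{subsec:words}. The theorem then follows from Stokes' theorem for a Chern--Simons form.

\subsection{Coefficient systems}\label{subsec:coeff}

Put $c=4$ for parts (1) and (2) of the theorem, and $c=6$ for part (3). Let $k=cq$. Divide the indices $1,\ldots,k$ into $c$ consecutive \emph{blocks} of length $q$. Call an index \emph{positive} if it lies in an odd-numbered block, and \emph{negative} otherwise. Set
\[
(\cU_i,u_i,\lambda_i,\epsilon_i)=
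\begin{cases}(\cU^+,u^+,2,1)&\text{if $i$ is positive,}\\ (\cU^-,u^-,-1,-1)&\text{if $i$ is negative.}\end{cases}
\]
If $i$ is the $l$-th index of the $s$-th block, put $n_i=l$ when $c=4$, and $n_i=\lceil s/2\rceil\,l$ when $c=6$. In both cases $\sum\epsilon_in_i=0$.

Choose positive real numbers $r_1,\ldots,r_k$ whose only rational linear relations are the multiples of
\begin{equation}\label{eq:relation}
\sum_i\lambda_ir_i=0 .
\end{equation}
In particular, the $r_i$ are distinct. Let $\EE$ be the ring of formal sums $\sum_{\mathbf d\in\Z^k}f_{\mathbf d}$ with $f_{\mathbf d}\in\FF_{d_1}\otimes_\Q\cdots\otimes_\Q\FF_{d_k}$, having only finitely many nonzero terms with $\sum r_id_i$ below any given bound. Let $v(f)$ be the least value of $\sum r_id_i$ which occurs in $f$. Then $\EE$ is complete, and $v(ff')\ge v(f)+v(f')$. The diagonal action of $t$ preserves $v$. Let $\iota_i\colon\FF\to\EE$ be the inclusion of the $i$-th factor. Multiplication by $\iota_i(f)$, for $f\ne0$, is a bijection which shifts $v$ by exactly $r_iv(f)$.

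For each index $i$, introduce a \emph{pair} of letters $\e_i,\bar\e_i$. Put
\[
\cM_{\e_i}=\EE\otimes_{\iota_i}\cV_1,\qquad
\cM_{\bar\e_i}=\begin{cases}\EE\otimes_{\iota_i}\overline{\cV_1}&\text{if $i$ is positive,}\\ \EE\otimes_{\iota_i}\overline{\cV_{-2}}&\text{if $i$ is negative.}\end{cases}
\]
For a set $I$ of letters, let $\cM_I=\bigotimes_{\e\in I}\cM_\e$. The tensor product is over $\EE$, and $\Gamma$ acts diagonally. This is a free $\EE$-module of finite rank. We give it the valuation defined by products of bases satisfying \eqref{eq:exact}. Then $t$ shifts the valuation by exactly
\[
\lambda_I=\sum_i\theta_i\lambda_ir_i ,
\]
where the $\theta_i$ are as follows. If $I$ contains neither letter of the $i$-th pair, then $\theta_i=0$. If it contains both, then $\theta_i=1$. Otherwise we say that $I$ \emph{splits} the pair. In that case $\theta_i=\frac12$ if $i$ is positive, and $\theta_i\in\{-1,2\}$ if $i$ is negative.

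\begin{lemma}\label{lem:generic}
Suppose $2\le|I|\le2k-2$. Then the action of $\Q\Gamma$ on $\cM_I$ either extends to $\K$, or factors through $\Q[t^{\pm1}]$ and extends to $\Q(t)$.
\end{lemma}

\begin{proof}
We use the following observation. If finitely many additive bijections of $\cM_I$ shift the valuation by distinct constants, then their sum is a bijection. To see this, factor out the term with the least shift and use a geometric series.

Suppose $I$ splits no pair. Then $A$ acts trivially. The $\theta_i$ are not all equal, so $\lambda_I\ne0$. By the observation, every nonzero element of $\Q[t^{\pm1}]$ acts bijectively.

Otherwise, let $j$ be the index of the split pair with the least $r_j$. An element $\alpha\in A$ acts by the scalar $\exp(\sum\pm\iota_i(\alpha))$, where the sum is over the split pairs. Let $f\in\Q[A]$ be nonzero, and let $f_d$ be the lowest term of its image in $\FF$. Then $f$ acts by $\pm\iota_j(f_d)$ plus terms of greater valuation. So it acts bijectively, and shifts the valuation by exactly $r_jd$.

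We claim that $\lambda_I\notin\Q r_j$. Otherwise, by the choice of the $r_i$, all the $\theta_i$ with $i\ne j$ are equal. Both positive and negative indices occur among these, so the common value is $0$ or $1$. Then $|I|=1$ or $|I|=2k-1$, contrary to the hypothesis. It follows that the nonzero terms of an element $\sum_lf_lt^l\in\Q\Gamma$ shift the valuation by distinct constants. So every nonzero element of $\Q\Gamma$ acts bijectively.
\end{proof}

If $I$ is a union of pairs, then $\cM_I$ contains the uncompleted tensor product $\cM_I^\circ=\bigotimes_\Q\cU_i$ over these pairs. Define
\[
\ev\colon\cM_I^\circ\to\Q((y)),\qquad \ev\Big(\bigotimes_ix_i\Big)=\prod_iu_i(x_i)(y^{n_i}).
\]
When $I$ is the set of all letters, we write $\cM$ and $\cM^\circ$. The map $\ev$ need not extend continuously to $\cM$, but the following is enough.

\begin{lemma}\label{lem:ev}
The map $\ev$ vanishes on $\cM^\circ\cap(t-1)\cM$.
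\end{lemma}

\begin{proof}
Give a variable $y_i$ the weight $|\lambda_i|r_i$. By \eqref{eq:relation}, the monomial $\prod y_i^{\epsilon_i}$ has weight zero. Let $Y$ be the group of Laurent monomials in the $y_i$ modulo this monomial. Let $\cN$ be the ring of formal rational combinations of elements of $Y$ which have finitely many terms below any given weight. There is a natural map $\Q[[y_1,\ldots,y_k]][y_1^{-1},\ldots,y_k^{-1}]\to\cN$. Let $\cN^\circ$ be its image.

Define $\Theta\colon\cM^\circ\to\cN^\circ$ by $\Theta(\bigotimes x_i)=\prod u_i(x_i)(y_i)$. Since $u_i$ is continuous and equivariant, the lowest weight in $u_i(x)(y_i)$ is at least $r_iv(x)$ minus a constant. So $\Theta$ is continuous. It extends to $\Theta\colon\cM\to\cN$, because $\cM^\circ$ is dense in $\cM$. We have $\Theta(tx)=\prod y_i^{\epsilon_i}\cdot\Theta(x)=\Theta(x)$ on $\cM^\circ$, and hence on $\cM$. Thus $\Theta$ vanishes on $(t-1)\cM$.

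The substitution $y_i\mapsto y^{n_i}$ is well defined on $Y$, since $\sum\epsilon_in_i=0$. As all $n_i$ are positive, only finitely many terms of an element of $\cN^\circ$ go to each power of $y$. So the substitution defines a map $\cN^\circ\to\Q((y))$. Its composition with $\Theta|_{\cM^\circ}$ is $\ev$, and the lemma follows.
\end{proof}

\subsection{Cyclic words}\label{subsec:words}

For a $\Q$-vector space $T$, let $\Cyc_m(T)$ be the quotient of $T^{\otimes m}$ by cyclic rotation. Let $\Tree_m(T)\subset\Cyc_m(T)$ be spanned by the products of two homogeneous Lie polynomials of total degree $m$. We embed $\bigwedge^2T$ in $T^{\otimes2}$ by $x\wedge x'\mapsto xx'-x'x$.

\begin{lemma}\label{lem:tree}
For $m\ge3$, the induced map $\Tree_m(\bigwedge^2T)\to\Tree_{2m}(T)$ is injective.
\end{lemma}

\begin{proof}
Let $\varrho$ be the rotation of $T^{\otimes2m}$ by one place. Represent an element of the kernel by a $\varrho^2$-invariant tensor $x\in(\bigwedge^2T)^{\otimes m}\subset T^{\otimes2m}$. Then $\varrho x=-x$. The tensor $x$ changes sign under the transpositions $(1\,2),(3\,4),\ldots$, and hence also under $(2\,3),(4\,5),\ldots$. So it is alternating. In particular, it is symmetric as an element of $(\bigwedge^2T)^{\otimes m}$. On the other hand, $\Tree_m(\bigwedge^2T)$ maps to zero in $\Sym^m(\bigwedge^2T)$, because one of the two Lie polynomials has degree at least two. Hence $x=0$.
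\end{proof}

Let $T_0$ be the vector space spanned by the $2k$ letters, and let $T_{j+1}=\bigwedge^2T_j$. Then $T_j\subset T_0^{\otimes2^j}$ has a basis, unique up to signs, consisting of balanced brackets of letters. For $1\le s\le c$, let $\beta_s\in T_{n-2}$ be the balanced bracket of the $q$ elements $[\e_i,\bar\e_i]$, where $i$ runs through the $s$-th block in order. By repeated use of Lemma~\ref{lem:tree}, there is a linear map $\tau\colon\Cyc_{2k}(T_0)\to\Q$ with the following property.
\begin{itemize}
\item If $c=4$, its restriction to $\Tree_4(T_{n-2})$ is the coefficient of the cyclic word $\beta_1\beta_2\beta_3\beta_4$.
\item If $c=6$, its restriction to $\Tree_3(T_{n-1})$ is the coefficient of the cyclic word $[\beta_1,\beta_2][\beta_3,\beta_4][\beta_5,\beta_6]$.
\end{itemize}

Let $\cB=\bigoplus_w\cM_{I(w)}\,w$. Here $w$ runs over the nonempty words with no repeated letter, and $I(w)$ is the set of letters of $w$. Multiply by concatenating words and tensoring coefficients, the product being zero if a letter is repeated. Then $\cB$ is a nilpotent $\Q$-algebra, on which $\Gamma$ acts by automorphisms. It is graded by length; we write $\cB_j$ for the part of length $j$. Define
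\[
\Tr\colon\cB\to\cM/(t-1)\cM
\]
by $\Tr(fw)=\tau(w)f$ if $w$ has length $2k$, and by zero on shorter words. This map is $\Gamma$-invariant, and $\Tr(xx')=\Tr(x'x)$.

\subsection{Proof of the vanishing theorem}

We use Sullivan's piecewise polynomial differential forms \cite{Sul}, with coefficients in local systems of $\Q$-vector spaces. They compute twisted cohomology and cup products. Regard $\cB$ as a local system by means of $\phi$. A \emph{connection} is a $\cB$-valued 1-form $\omega=\sum\omega_j$, where $\omega_j$ has length $j$. Its curvature is $F=d\omega+\omega\wedge\omega=\sum F_j$. We have
\begin{equation}\label{eq:CS}
\Tr(F\wedge F)=d\Tr\big(\omega\wedge d\omega+\tfrac23\,\omega\wedge\omega\wedge\omega\big).
\end{equation}
Since $\cB$ is nilpotent, holonomy is given by finite sums of iterated integrals.

For each letter $\e$, the cocycle $z_1$ or $z_{-2}$ gives a cocycle $z_\e\colon\pi\to\cM_\e$. Let $\omega_1$ be a closed form with holonomy $\sum_\e z_\e\,\e$.

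Suppose $\omega_1,\ldots,\omega_{j-1}$ have been chosen so that the curvature vanishes in lengths less than $j$. Then holonomy is a homomorphism
\[
\pi\to(1+\cB/\cB_{\ge j})\rtimes\Gamma .
\]
It sends $\pi^{(2)}$ into $1+\cB_{\ge1}$, and hence sends $\pi^{(2+i)}$ into $1+\cB_{\ge2^i}$. For $2^i<j$, the term of length $2^i$ is a $\pi$-equivariant homomorphism $\ell_i\colon\pi^{(2+i)}\to\cB_{2^i}$. These homomorphisms satisfy
\[
\ell_0(x)=\sum_\e z_\e(x)\,\e,\qquad \ell_{i+1}([x,x'])=[\ell_i(x),\ell_i(x')],
\]
where the last bracket is the commutator in the algebra $\cB$. So we can write $\ell_i(x)=\sum_\beta U_\beta(x)\beta$, where $\beta$ runs over the basis brackets of $T_i$ with no repeated letter. The coefficients satisfy
\begin{equation}\label{eq:recursion}
U_{[\beta,\beta']}([x,x'])=U_\beta(x)\otimes U_{\beta'}(x')-U_\beta(x')\otimes U_{\beta'}(x).
\end{equation}

The form $F_j$ is closed, by the Bianchi identity. We can choose $\omega_j$ to make it vanish if and only if its cohomology class is zero. Let $S$ be a closed surface on which $\phi$ is trivial, with symplectic basis $\{x_l,x_l'\}$. By Stokes' theorem, $\int_SF_j$ is, up to a universal sign, the term of length $j$ in the product of the commutators of the holonomies of $x_l$ and $x_l'$. Consequently, for a $(2+i)$-surface $S$,
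\begin{equation}\label{eq:surface}
\int_SF_j=0\quad\text{if }j<2^{i+1},\qquad
\int_SF_j=\pm\sum_l[\ell_i(x_l),\ell_i(x_l')]\quad\text{if }j=2^{i+1}.
\end{equation}

Finally, suppose $2\le j\le2k-2$. By Lemma~\ref{lem:generic}, $\cB_j$ is a direct sum of vector spaces over $\K$ and over $\Q(t)$. So a class in $H^2(-;\cB_j)$ is determined by its values on $H_2(-;\K)$ and $H_2(-;\Q(t))$. Put $m=2^{n-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}(1) and (2)]
Here $c=4$, so there are $2k=2m$ letters. The surfaces $L_j$ and $D_j$ are $n$-surfaces, and they form a basis of homology over both skew fields. By \eqref{eq:surface} and induction on length, we can choose $\omega$ so that its curvature vanishes in lengths less than $m$. In particular, $\ell=\ell_{n-2}$ is defined on $\pi^{(n)}$.

By \eqref{eq:recursion}, each $U_{\beta_s}$ takes values in the uncompleted tensor product. The same recursion shows that $\ev\circ U_{\beta_s}$ satisfies \eqref{eq:U}, with the sign $+$ for odd $s$ and $-$ for even $s$. The commutators in \eqref{eq:U} generate $\pi^{(n)}$. Hence we may define
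\[
U^+=\ev\circ U_{\beta_1}=\ev\circ U_{\beta_3},\qquad U^-=\ev\circ U_{\beta_2}=\ev\circ U_{\beta_4}.
\]
The formula for conjugation follows from \eqref{eq:U} and the equivariance of $u^\pm$. This proves (1).

For an $n$-surface $S$, put $\ell(S)=\sum_l[\ell(x_l),\ell(x_l')]$. We base $L_j$ and $D_j$ by a common path to their intersection point. The local system is trivial near $L_j\cup D_j$. So we can multiply the Thom classes of these surfaces by constant coefficients in $\cB$. By \eqref{eq:surface},
\[
\pm[F_m]=\sum_j\big(\ell(L_j)\,\mathrm{Th}(D_j)+\ell(D_j)\,\mathrm{Th}(L_j)\big)\ \in H^2(Z;\cB_m),
\]
because both sides have the same values on all the $L_j$ and $D_j$. Since $\Tr$ is supported in length $2m$, we have $\Tr(F\wedge F)=\Tr(F_m\wedge F_m)$. Integrating \eqref{eq:CS} over $Z$ gives
\begin{equation}\label{eq:trace}
\sum_j\Tr\big(\ell(L_j)\,\ell(D_j)\big)=0\quad\text{in }\cM/(t-1)\cM .
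\end{equation}

Put $\xi_{ss'}(S)=\sum_l\big(U_{\beta_s}(x_l)\otimes U_{\beta_{s'}}(x_l')-U_{\beta_s}(x_l')\otimes U_{\beta_{s'}}(x_l)\big)$. The product $\ell(L_j)\ell(D_j)$ is a combination of elements of $\Tree_4(T_{n-2})$ with coefficients in $\cM$. By the choice of $\tau$, its trace is represented by
\[
\xi_{12}(L_j)\xi_{34}(D_j)+\xi_{23}(L_j)\xi_{41}(D_j)+\xi_{34}(L_j)\xi_{12}(D_j)+\xi_{41}(L_j)\xi_{23}(D_j)\ \in\cM^\circ .
\]
The map $\ev$ takes $\xi_{12}$ and $\xi_{34}$ to $\xi$, and takes $\xi_{23}$ and $\xi_{41}$ to $-\xi$. By \eqref{eq:trace} and Lemma~\ref{lem:ev}, we obtain $4\sum_j\xi(L_j)\xi(D_j)=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}(3)]
Here $c=6$, so there are $2k=3m$ letters.

The kernel of the surjection $\pi^\circ\to\pi$ is normally generated by the meridians $\mu_j$ of the $L_j$. Suppose it lies in $(\pi^\circ)^{(i)}$, where $i\le n$. Then $\pi_1(D_j\cap Z^\circ)$ maps into $(\pi^\circ)^{(i)}$, so $\mu_j\in(\pi^\circ)^{(i+1)}$. By induction, the kernel lies in $(\pi^\circ)^{(n+1)}$. Since $L_j$ is an $(n+1)$-surface, $\pi_1(L_j\times S^1)$ maps into $(\pi^\circ)^{(n+1)}$.

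Next, $H_2(\partial Z^\circ)\to H_2(Z^\circ)$ is onto with coefficients in $\K$ or $\Q(t)$. Indeed, the image in $H_2(Z)$ of a class in $H_2(Z^\circ)$ is orthogonal to all the $L_j$, so it is a combination of them. After subtracting parallel copies of the $L_j$, we are left with a class coming from $H_3(Z,Z^\circ)$. Such a class is carried by $\partial Z^\circ$.

Thus $H_2(Z^\circ)$ is spanned by $(n+1)$-surfaces over both skew fields. Apply the inductive construction of $\omega$ to $Z^\circ$. Since $2m\le2k-2$, formula \eqref{eq:surface} gives a connection on $Z^\circ$ whose curvature vanishes in lengths less than $2m$. In particular, $\ell_{n-1}$ is defined on $(\pi^\circ)^{(n+1)}$. Put
\[
\widetilde X_i=U_{[\beta_{2i-1},\beta_{2i}]},\qquad X_i=\ev\circ\widetilde X_i\qquad(i=1,2,3).
\]
By \eqref{eq:recursion}, \eqref{eq:U}, and the choice of exponents in $\ev$, we have $X_i([x,x'])=\xi(x,x')(y^i)$. In particular, $X_i$ is conjugation invariant.

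Now $\Tr$ is supported in length $3m$, so $\Tr(F\wedge F)=0$. By \eqref{eq:CS}, the Chern--Simons form has integral zero over $\partial Z^\circ$. On $\partial Z^\circ$, the holonomy is trivial in lengths less than $m$. So there is a section of $1+\cB$ over $\partial Z^\circ$ which, as a gauge transformation, makes $\omega_j$ vanish there for $j<m$. We extend this section over $Z^\circ$ and apply it. We then discard the terms of $\omega$ of length at least $2m$. The curvature still vanishes in lengths less than $2m$, so the integral is still zero.

All the remaining $\omega_j$ are closed on $\partial Z^\circ$, and $\omega_m$ represents $\pm\ell_{n-1}$ there. Hence
\[
\int_{\partial Z^\circ}\Tr(\omega_m\wedge\omega_m\wedge\omega_m)=0 .
\]
For a symplectic basis $\{x_l,x_l'\}$ of a parallel copy of $L_j$, the integral over $L_j\times S^1$ is
\[
\pm3\sum_l\Tr\big([\ell_{n-1}(x_l),\ell_{n-1}(x_l')]\,\ell_{n-1}(\mu_j)\big),
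\]
with a sign independent of $j$. By the choice of $\tau$, this is represented by
\[
\pm3\,\big\langle\widetilde X_1\cup\widetilde X_2\cup\widetilde X_3,\,[L_j\times S^1]\big\rangle\in\cM^\circ .
\]
Summing over $j$ and applying Lemma~\ref{lem:ev} completes the proof.
\end{proof}

\end{document}
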